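\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Singular sets of dimension larger than $N-2$]
{Singular sets of dimension larger than $N-2$\\ for vectorial free discontinuity problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The singular set of a minimizing crack in $\R^N$ is expected to have dimension at most $N-2$, and the gradient is expected to lie in $L^p$ for all $p<4$. We show that both statements fail for vectorial problems in every dimension $N\ge3$. The counterexamples have constant coefficients, form an open set of positive definite quadratic energies, and arise in $\R^3$ from polynomial boundary data. For the Griffith energy in $\R^3$, we find an open set of elasticity tensors for which no half-plane is a minimizing crack. For these materials, no minimizer has a $C^1$ crack front.
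\end{abstract}

\maketitle

\section{Introduction}

In the theory of brittle fracture of {\sc Francfort and Marigo} \cite{FM}, a displacement $u$ and a closed crack $K$ in a body $\Omega\subset\R^N$ minimize the \emph{Griffith energy}
\begin{equation}\label{eq:griffith}
\int_{\Omega\sm K}\mathbb Ce(u):e(u)\,dx+\HH^{N-1}(K),
\end{equation}
where $e(u)=(\nabla u+\nabla u^T)/2$. Like the scalar Mumford--Shah functional, this energy has the form
\begin{equation}\label{eq:general}
\int_{\Omega\sm K}Q(\nabla u)\,dx+\HH^{N-1}(K)
\end{equation}
for a quadratic form $Q$ with constant coefficients. A basic question is the size of the set $K^*$ of points where $K$ fails to be a $C^1$ hypersurface. The model singularities, crack fronts and junctions, have codimension two, and near a front the gradient grows like the inverse square root of the distance. This suggests that
\begin{equation}\label{eq:conj}
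\dim K^*\le N-2\qquad\text{and}\qquad \nabla u\in L^p_{\rm loc}\ \text{ for all }p<4 .
\end{equation}
In the scalar case the expectation goes back to {\sc De Giorgi} \cite{DG}, and {\sc Ambrosio, Fusco, and Hutchinson} \cite{AFH} showed that the second property implies the first.

For the Mumford--Shah functional, it is known in every dimension that $\dim K^*<N-1$, see \cite{David}, and that $\nabla u\in L^p_{\rm loc}$ for some $p>2$ \cite{DLF,DPF}. In the plane, the Mumford--Shah conjecture was recently proved by {\sc Deangelis} \cite{Dea} and in \cite{OAI}. For the planar Griffith energy, {\sc Friedrich, Labourie, and Stinson} \cite{FLS} proved that $\dim K^*<1$ and that $e(u)\in L^p_{\rm loc}$ for some $p>2$, and they expect the sharp form of \eqref{eq:conj} to hold. {\sc Labourie, Lemenant, and Nahon} \cite{LLN} then classified the singularities of connected cracks in isotropic planar elasticity. In higher dimensions, Griffith cracks are uniformly rectifiable \cite{Lab}, and epsilon-regularity holds under a separating condition \cite{LL2}. All of these results point towards \eqref{eq:conj}, and we know of no earlier counterexample for an energy of the form \eqref{eq:general}.

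We prove two results showing that the vectorial theory departs from this picture in dimension three:
\begin{itemize}
\item For an open set of positive definite forms $Q$, \emph{both parts of \eqref{eq:conj} are false}.
\item For an open set of elasticity tensors, the Griffith energy admits \emph{no regular crack front}, whatever its orientation and its mode of loading.
\end{itemize}

\noindent\textbf{Size of the singular set.}
The first result plays a role similar to that of De Giorgi's example \cite{DG68} for elliptic systems. Its precise form is Theorem \ref{th:main}.

\begin{theorem*}
Let $N\ge3$. There are a positive definite quadratic form $Q$ on $\R^{6\times N}$ and a local minimizer $(u,K)$ of \eqref{eq:general} such that $\dim K^*>N-2$ and $\nabla u\notin L^p_{\rm loc}$ for some $p<4$.
\end{theorem*}

We describe the mechanism for $N=3$. The form $Q$ contains a term $|\delta^{-1}\curl u-L\nabla u|^2$, where $L$ is linear and $\delta$ is small. A curl has no divergence, so this term cannot vanish in an uncracked region where the `charge' $\dv L\nabla u$ is nonzero. However, $u$ can circulate around a thin tubular crack. Such a tube behaves like a conducting wire, and a fine array of wires screens the charge at almost no cost in area. We choose $Q$ so that the only equilibria without charge are polynomials. As a result, a crack of low density is surrounded by wires of large total length. These wires are again cracks of low density, and the same happens to them at their own scale.

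The minimizer is not explicit. To carry out the argument we must pass to the limit $\delta\to0$ with no information on the geometry of $K$. The main obstacle is that a cutoff function creates a curl, which is penalized by $\delta^{-2}$. We instead regard $u$ as a pair of one-forms and pull it back by maps that collapse small cells to points. The centers of collapse are chosen by averaging, as in the deformation theorem of {\sc Federer and Fleming} \cite{FF}. That thin inclusions can have a macroscopic effect is a familiar idea in homogenization \cite{CM}.

\noindent\textbf{Crack fronts in linear elasticity.}
The same wires are available in some anisotropic elastic materials. We refer to Theorem \ref{th:fronts} for the full statement.

\begin{theorem*}
There is an open set of elasticity tensors in $\R^3$, containing transversely isotropic ones, for which no blow-up of the crack of a Griffith minimizer is a half-plane.
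\end{theorem*}

In isotropic solids, straight fronts can be linearly unstable under mixed-mode loading, see {\sc Leblond, Karma, and Lazarus} \cite{LKL}. Our mechanism is different, and it rules out all straight fronts at once.

We stress what is not proved. We do not obtain $\dim K^*>N-2$ for the Griffith energy itself: our pull-back construction requires the stiff term to be an exterior derivative, and $\curl u$ is not a function of $e(u)$. Our results also say nothing about $N=2$ or about the scalar functional.

\noindent\textbf{Organization of the paper.}
Section \ref{sec:notions} defines the energies and states the theorems. Section \ref{sec:prelim} contains a compactness theorem, the construction of wires, and two facts on the limit equations. Section \ref{sec:limits} studies the limit $\delta\to0$. The two theorems are proved in Sections \ref{sec:dimension} and \ref{sec:fronts}.

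\section{Basic notions and main results}\label{sec:notions}

\subsection{Basic notions}
Let $\Omega\subset\R^3$ be open. We write $B(x,r)$ for open balls, $B_r=B(0,r)$, $S_r=\partial B_r$, $x=(x',x_3)$, and $a\odot b=(a\otimes b+b\otimes a)/2$. For $GSBV$ functions and sets of finite perimeter we follow \cite{AFP}. The space $GSBV^2$ consists of the $GSBV$ functions with $\nabla u\in L^2$ and $\HH^2(J_u)<\infty$. Derivatives of such functions, including $\curl u$, are \emph{always computed from the approximate gradient}.

\noindent\textbf{Local minimizers.}
For a positive definite quadratic form $Q$ on $\R^{6\times3}$ and $u\in GSBV^2(\Omega;\R^6)$, let
$$E_Q(u,A):=\int_AQ(\nabla u)\,dx+\HH^2(J_u\cap A).$$
We call $u$ a \emph{local minimizer} if $E_Q(u,\Omega)\le E_Q(v,\Omega)$ whenever $\{u\ne v\}\subset\subset\Omega$. Its \emph{crack} $K$ is the support of the restriction of $\HH^2$ to $J_u$. The \emph{singular set} $K^*$ consists of the points of $K$ near which $K$ is not a $C^1$ surface.

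The density lower bound of \cite{DCL}, \cite[Section 7.2]{AFP} holds for $E_Q$ with the same proof, because solutions of elliptic systems with constant coefficients are smooth (compare \cite[Section 5]{CCI}). Hence $\HH^2(K\sm J_u)=0$, and $(u,K)$ is a local minimizer of \eqref{eq:general}. We use this only to recognize points of low density as points of $K^*$.

\noindent\textbf{The quadratic forms.}
Write $u=(u^1,u^2)$ with $u^1,u^2\in\R^3$, and $\curl u:=(\curl u^1,\curl u^2)$. For $\delta>0$ we set
\begin{align*}
Q_0(\nabla u)&:=\sum\nolimits_{i,j=1}^3\big[(\partial_ju^1_i)^2+ij\,(\partial_ju^2_i)^2\big],\\
L\nabla u&:=\big((\partial_1u^1_1,\ \partial_2u^2_2,\ 0),\ (\partial_1u^2_1,\ \partial_2u^1_2,\ 0)\big),\\
Q_\delta(\nabla u)&:=Q_0(\nabla u)+|\delta^{-1}\curl u-L\nabla u|^2 .
\end{align*}
For $\eps\le1/2$, let $\QQ_\eps$ be the open set of quadratic forms $Q$ such that, for some $\delta\in(0,\eps)$, we have $|Q(F)-Q_\delta(F)|<\eps Q_\delta(F)$ for all $F\neq0$.

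\noindent\textbf{The elasticity tensors.}
For $e\in\R^{3\times3}_{\rm sym}$ and $\delta\ge0$, let
$$\BB_\delta e:=\big(e_{11}-e_{22},\ 2e_{12},\ 2e_{13},\ 2e_{23},\ e_{33}-\delta(e_{11}+e_{22}),\ \delta(e_{11}+e_{22})\big)\in\R^6 .$$
If $\delta>0$, the form $|\BB_\delta e|^2$ is positive definite and invariant under rotations about the $x_3$-axis. Let $\mathcal C_\eps$ be the open set of elasticity tensors $\mathbb C$ such that, for some $\delta\in(0,\eps)$, we have $\big|\mathbb Ce:e-|\BB_\delta e|^2\big|<\eps|\BB_\delta e|^2$ for all $e\ne0$.

\noindent\textbf{Griffith almost-minimizers.}
As in \cite{FLS,LL}, we consider pairs $(u,K)$ with $K$ relatively closed in $\Omega$ and $u\in W^{1,2}_{\rm loc}(\Omega\sm K;\R^3)$. Suppose that the energy \eqref{eq:griffith} is locally finite and that $K$ has positive area near each of its points. The pair is an \emph{almost-minimizer} if no change inside a ball $B(x,r)\subset\subset\Omega$ lowers the energy by more than $h(r)r^2$, where $h$ is nondecreasing and $h(0^+)=0$. It is a \emph{local minimizer} if $h=0$. A \emph{blow-up} of $K$ is a local Hausdorff limit of sets $(K-x)/r_i$ with $r_i\to0$.

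\subsection{Main results}

\begin{theorem}[Large singular sets]\label{th:main}
There are $\eps,\kappa>0$ such that for each $Q\in\QQ_\eps$ there is $\eta\in(0,1]$ with the following property. Let $g(x):=((\kappa x_1^2,0,0),0)$. The functional $E_Q(\cdot,\overline{B_1})$ attains its minimum among the $u\in GSBV^2(B_2;\R^6)$ with $u=g$ outside $B_1$, and every minimizer satisfies:
\begin{itemize}
\item[(i)] There is a compact set $\Sigma\subset K\cap B_1$ with $\dim\Sigma\ge1+\eta$ such that
$$\liminf_{r\to0}r^{-2}\HH^2(J_u\cap B(x,r))\le1/100\qquad\text{for all }x\in\Sigma .$$
In particular, $\Sigma\subset K^*$.
\item[(ii)] $\nabla u\notin L^{4-2\eta}_{\rm loc}(B_1)$.
\end{itemize}
\end{theorem}

Here $\dim$ is the Hausdorff dimension. The density bound shows that the points of $\Sigma$ are neither smooth fronts nor smooth junctions.

The case $N>3$ follows at once. By Fubini's theorem and slicing, $(x,y)\mapsto u(x)$ is a local minimizer in $B_1\times\R^{N-3}$ for the form $Q(\nabla_xu)+|\nabla_yu|^2$. Its singular set contains $\Sigma\times\R^{N-3}$, which has dimension at least $N-2+\eta$.

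\begin{theorem}[No regular fronts]\label{th:fronts}
There is $\eps>0$ such that the following holds for all $\mathbb C\in\mathcal C_\eps$.
\begin{itemize}
\item[(i)] No Griffith local minimizer in $\R^3$ has a half-plane as its crack.
\item[(ii)] If $(u,K)$ is a Griffith almost-minimizer, no blow-up of $K$ is a half-plane. In particular, if $K$ is a $C^1$ surface with boundary in some open subset of $\Omega$, then that boundary is empty.
\end{itemize}
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Labelled fields and compactness}
Along a sequence of minimizers, the values on the two sides of a crack may drift infinitely far apart. We record this with an integer label. A \emph{field} is a map $U=(u,\varphi)\in GSBV^2(\Omega;\R^6\times\R)$ with $\varphi$ integer-valued. We set
$$\mu_U(A):=\HH^2(J_U\cap A),\qquad E_Q(U,A):=\int_AQ(\nabla u)\,dx+\mu_U(A),$$
and we denote by $\MM_Q(\Omega)$ the class of local minimizers among fields. If $u$ is a local minimizer, then $(u,0)\in\MM_Q(\Omega)$, because a competitor $(u',\varphi')$ has at least the energy of $u'+\varphi'e_1$.

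We call $U$ \emph{curl-free} if $\curl u=0$ a.e. We write $E_0:=E_{Q_0}$, and we let $\MM_0(\Omega)$ be the class of curl-free fields that minimize $E_0$ locally among curl-free fields. All these classes are invariant under the rescaling $(r^{-1/2}u(x+r\cdot),\varphi(x+r\cdot))$. Comparison with the field that vanishes in a ball shows that their members have energy at most $4\pi r^2$ in each $B(x,r)\subset\Omega$.

\begin{lemma}[Compactness]\label{lem:compact}
Let $U_n=(u_n,\varphi_n)$ be fields in a ball $\Omega$ with $\|\nabla u_n\|_{L^2}+\mu_{U_n}(\Omega)$ bounded. Replace $\varphi_n$ by $n\varphi_n$, which affects neither energies nor minimality. Then, along a subsequence, there are a field $V=(v,\psi)$ and constants $c_n^j\in\R^6\times\Z$, $j\in\Z$, such that $|c_n^i-c_n^j|\to\infty$ for distinct values $i,j$ of $\psi$, and
$$U_n-c_n^{\psi}\to(v,0)\ \text{a.e.},\qquad \nabla u_n\rightharpoonup\nabla v\ \text{in }L^2,\qquad \mu_V(A)\le\liminf_n\mu_{U_n}(A)\ \text{ for open }A .$$
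\end{lemma}

We call $V$ a \emph{limit} of $(U_n)$. The lemma is the compactness theorem modulo piecewise constant functions, see \cite[Theorem 1.1, Remark 3.4]{FS} and \cite[Theorem 1.1]{CC}. The label $\psi$ numbers the pieces of the limiting Caccioppoli partition. Since the labels of $U_n$ lie in $n\Z$, the last component of the limit is constant on each piece, and we have absorbed it into $c_n^j$.

\subsection{Screening by wires}

\begin{lemma}\label{lem:wires}
Let $g\in C_c^\infty(\R^3)$. For small $h>0$ there is a map $y=y^h\colon\R^3\to\R^2$, supported in the support of $g$ and smooth with bounded gradient outside a compact set $\Gamma_h$, such that, as $h\to0$, we have $\HH^2(\Gamma_h)\to0$ and, in $L^2$,
$$y\to0,\qquad\partial_3y\to0,\qquad\partial_1y_2-\partial_2y_1\to0,\qquad\partial_1y_1+\partial_2y_2\to g .$$
Moreover, for $f\in L^2(B_1;\R^6)$ and $\delta_n\to0$, there are $z_n\in SBV^2(B_1;\R^6)$ with compact support such that
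\begin{equation}\label{eq:screen}
\|z_n\|_{L^2}+\|\nabla z_n\|_{L^2}+\|\delta_n^{-1}\curl z_n-f\|_{L^2}+\HH^2(J_{z_n})\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be a $\Z^2$-periodic function with $\Delta G=1$ outside $\Z^2$ and logarithmic singularities on $\Z^2$. Let $Y$ be $0$ in the discs of radius $h^2$ centered on $\Z^2$, and $\nabla G$ elsewhere. Set $y(x):=h\,g(x)Y(x'/h)$. This map jumps on $O(h^{-2})$ cylinders of radius $h^3$ and bounded length, with total area $O(h)$. The map $y$, and the terms in which a derivative falls on $g$, are $O(h|\log h|^{1/2})$ in $L^2$. Outside the discs, $Y$ has divergence $1$ and curl $0$. This proves the first claim.

The curl of $(-y_2,y_1,0)$ converges to $ge_3$. Permuting coordinates, adding, and approximating $f$ by smooth maps, we find compactly supported $z^m$ with $\curl z^m\to f$ and $\HH^2(J_{z^m})\to0$. Take $z_n:=\delta_nz^{m(n)}$ with $m(n)\to\infty$ slowly enough.
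\end{proof}

\subsection{The limit equations}
Let $\tilde\Delta:=\partial_1^2+2\partial_2^2+3\partial_3^2$. An \emph{equilibrium} in a ball is a map $H=(\nabla h_1,\nabla h_2)$ with $\Delta^2h_1=\tilde\Delta^2h_2=0$. These are the Euler--Lagrange equations of $\int Q_0(\nabla H)$ among curl-free Sobolev maps, and their solutions are analytic. The \emph{charge} of $H$ is
$$\rho(H):=\dv L\nabla H=\big(\partial_1^3h_1+\partial_2^3h_2,\ \partial_2^3h_1+\partial_1^3h_2\big).$$

\begin{lemma}\label{lem:poly}
There is $d_0\in\mathbb N$ such that every equilibrium with $\rho(H)=0$ is a polynomial of degree at most $d_0$.
\end{lemma}

\begin{proof}
The equations imply that $h_1$ is annihilated by $\Delta^2$, $\partial_1^6-\partial_2^6$, $\tilde\Delta^2\partial_1^3$, and $\tilde\Delta^2\partial_2^3$. Let $\xi\in\mathbb C^3$ be a common zero of their symbols. If $\xi_1=\xi_2=0$, then $\xi=0$. Otherwise the symbols of $\Delta$ and $\tilde\Delta$ both vanish at $\xi$, so $\xi_1^2=\xi_3^2$ and $\xi_2^2=-2\xi_3^2$. Then $0=\xi_1^6-\xi_2^6=9\xi_3^6$, and again $\xi=0$. By the Nullstellensatz, all derivatives of $h_1$ of some fixed order vanish. For $h_2$, exchange $\Delta$ and $\tilde\Delta$.
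\end{proof}

The next estimate says that a small crack releases little energy from an equilibrium. We write $Q_0(\cdot,\cdot)$ for the bilinear form of $Q_0$.

\begin{lemma}\label{lem:release}
Let $t\in[1/8,1]$, $q\in(2,\infty)$, and let $H$ be an equilibrium in $B_t$. Let $w\in GSBV^2(\R^3;\R^6)$ be curl-free and vanish outside $B_t$, and set $m:=\HH^2(J_w)$. Then
$$\Big|\int_{B_t}Q_0(\nabla H,\nabla w)\,dx\Big|\le C_q\,\|\nabla H\|_{L^q(B_t)}\,m^{\frac34-\frac3{2q}}\,\|\nabla w\|_{L^2}.$$
\end{lemma}

\begin{proof}
By H\"older's inequality we may assume that $m$ is small. We treat the two $\R^3$-valued blocks separately. The integrand is $\Theta_0:\nabla w$, where $\Theta_0$ is symmetric and $\dv\dv\Theta_0=0$. By the Poincar\'e lemma in Sobolev spaces \cite{CMc}, $\dv\Theta_0$ is the curl of an $L^q$ vector field. Adding a skew-symmetric matrix field to $\Theta_0$ therefore makes it divergence-free. Its rows are then curls of $W^{1,q}$ fields, which we extend and cut off. This gives a divergence-free $\Theta$, compactly supported in $B_2$, with $\|\Theta\|_{L^q}\le C\|\nabla H\|_{L^q}$. As $\nabla w$ is symmetric, $\int\Theta_0:\nabla w=\int\Theta:\nabla w$.

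By \cite{CCS}, there are a set $\omega$ and $\hat w\in H^1(B_2;\R^3)$ with $|\omega|\le Cm^{3/2}$, $\hat w=w$ outside $\omega$, and $\|e(\hat w)\|_{L^2}\le C\|e(w)\|_{L^2}$. Since $\hat w$ vanishes on most of $B_2\sm B_1$, Korn's inequality gives $\|\nabla\hat w\|_{L^2}\le C\|\nabla w\|_{L^2}$. Now $\int\Theta:\nabla w=\int_\omega\Theta:(\nabla w-\nabla\hat w)$, and H\"older's inequality concludes the proof.
\end{proof}

\section{Limits of minimizers}\label{sec:limits}

\subsection{Cutting off without creating a curl}
Given $\delta_n\in(0,1]$ and a field $W$ with $\R^6$-valued part $w$, set
$$D_n(W,A):=\int_A\big(|\nabla w|^2+\delta_n^{-2}|\curl w|^2\big)\,dx+\mu_W(A).$$

\begin{lemma}\label{lem:cutoff}
Let $0<a<b$, and let $W_n$ be fields with $W_n\to0$ in measure in $B_b$ and $\sup_nD_n(W_n,B_b)<\infty$. Then there are $t_n\in(a,b)$ and fields $\tilde W_n$ such that $\tilde W_n=W_n$ outside $B_{t_n}$, $\tilde W_n=0$ in $B_a$, and $D_n(\tilde W_n,\overline{B_{t_n}})\to0$.
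\end{lemma}

\begin{proof}
\emph{Step 1: Truncation.}
For fixed $\tau>0$, the integral of $|\nabla w_n|$ over $\{|W_n|>\tau\}$ tends to zero. By the coarea formula and a diagonal argument, there are $\tau_n\to0$ such that $Z_n:=\{|W_n|>\tau_n\}$ has bounded perimeter in $B_b$ and $|Z_n|\to0$. Let $\bar w$ be $w_n$ outside $Z_n$ and $0$ in $Z_n$. For large $n$ we have $|\bar w|\le\tau_n$ and $(\bar w,0)=W_n$ outside $Z_n$. The measure $\nu_n:=D_n((\bar w,0),\cdot)$ has bounded mass.

Fix $\gamma\in(0,1)$ and a small $\ell>0$. By averaging, choose $t=t_n$ in the middle third of $(a,b)$ such that
\begin{equation}\label{eq:goodt}
\nu_n(B_{t+20\ell}\sm B_{t-20\ell})\le C\ell,\qquad\HH^2(Z_n\cap S_t)\le C|Z_n| ,
\end{equation}
and such that the traces of $W_n$ and $\bar w$ on both sides of $S_t$ agree with their restrictions.

\emph{Step 2: Collapsing a cell.}
Divide $S_t$ into $O(\ell^{-2})$ curvilinear squares of size comparable to $\ell$ and diameter at most $\ell$. The cones over these squares divide the shell $\{t-\gamma\ell<|x|<t\}$ into open cells. Their lateral walls have total area at most $C\gamma$.

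For a cell $\Lambda$, let $o_\Lambda$ be a point at depth $5\ell$ below its square, and let $o\in B(o_\Lambda,\ell)$. For $x\in\Lambda$ we have $3\ell\le(x-o)\cdot x/|x|\le|x-o|\le8\ell$. Define
$$\Phi(x):=o+\zeta(x)(x-o),\qquad\zeta(x):=3s^2-2s^3,\qquad s:=\frac{|x|-t+\gamma\ell}{\gamma\ell}.$$
The map $\Phi$ preserves the rays from $o$ and is increasing along them, so it is injective on $\Lambda$. From $D\Phi=\zeta I+(x-o)\otimes\nabla\zeta$ we get
$$\det D\Phi=\zeta^2\big(\zeta+\nabla\zeta\cdot(x-o)\big)\ge c\,\zeta^{5/2},\qquad|(D\Phi)^{-1}|\le C/\zeta,\qquad\zeta\ge\frac{|\Phi-o|}{8\ell},$$
and $|D\Phi|+\ell|D^2\Phi|\le C_\gamma$.

In $\Lambda$, set $\tilde w^k:=D\Phi^T\,\bar w^k\circ\Phi$ for $k=1,2$. This is the pull-back of a one-form, so the second derivatives of $\Phi$ cancel in its curl. Thus
$$|\curl\tilde w|\le C_\gamma|\curl\bar w|\circ\Phi,\qquad|\nabla\tilde w|\le C_\gamma\big(|\nabla\bar w|\circ\Phi+\tau_n/\ell\big),\qquad J_{\tilde w}\cap\Lambda\subset\Phi^{-1}(J_{\bar w}).$$
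By a change of variables and the area formula,
$$D_n((\tilde w,0),\Lambda)\le C_\gamma\int_{B(o_\Lambda,9\ell)}\Big(\frac{\ell}{|y-o|}\Big)^{5/2}d\nu_n(y)+C_\gamma\tau_n^2\ell .$$
As $5/2<3$, averaging over $o$ gives a center for which the integral is at most $C\nu_n(B(o_\Lambda,9\ell))$. We fix such a center for each cell.

\emph{Step 3: Conclusion.}
Let $\tilde W_n$ be $0$ in $B_{t-\gamma\ell}$, $(\tilde w,0)$ in the cells, and $W_n$ outside $B_t$. On the inner sphere $D\Phi=0$, so there is no jump there. On $S_t$ we have $\Phi={\rm id}$ and $D\Phi=I$, so jumps occur only in $Z_n\cap S_t$. The balls $B(o_\Lambda,9\ell)$ have bounded overlap. Adding the lateral walls and using \eqref{eq:goodt}, we obtain
$$D_n(\tilde W_n,\overline{B_t})\le C\gamma+C_\gamma(\ell+\tau_n^2/\ell)+C|Z_n| .$$
Let $n\to\infty$, then $\ell\to0$, then $\gamma\to0$, and take a diagonal sequence.
\end{proof}

\begin{proposition}[Convergence of minimizers]\label{prop:limit}
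Let $U_n\in\MM_{Q_n}(B_1)$ have the limit $V=(v,\psi)$. Suppose that either
\begin{itemize}
\item[(a)] $Q_n=Q$ is a fixed positive definite form, or
\item[(b)] $Q_n\in\QQ_{1/n}$, with associated parameter $\delta_n$.
\end{itemize}
Then $\mu_{U_n}\to\mu_V$ weakly$^*$ and $\nabla u_n\to\nabla v$ in $L^2_{\rm loc}$. In case {\rm(a)}, $V\in\MM_Q(B_1)$. In case {\rm(b)}, $V\in\MM_0(B_1)$ and
\begin{equation}\label{eq:noField}
\delta_n^{-1}\curl u_n\to L\nabla v\quad\text{in }L^2_{\rm loc}(B_1).
\end{equation}
\end{proposition}

\begin{proof}
We prove (b). Case (a) is the same with $z_n=0$, $\delta_n=1$, and no constraint on the curl.

The energy bound gives $\|\curl u_n\|_{L^2}\le C\delta_n$, so $V$ is curl-free. Let $a<b<1$ with $\mu_V(S_a)=0$. Let $V'=(v',\psi')$ be a curl-free field that equals $V$ outside a compact subset of $B_a$, and take $z_n$ as in \eqref{eq:screen} for $f=L\nabla v'$. The fields $W_n:=U_n-c_n^\psi-(v+z_n,0)$ satisfy the hypotheses of Lemma \ref{lem:cutoff}. The field
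$$U_n':=c_n^{\psi'}+(v'+z_n,0)+\tilde W_n$$
equals $U_n$ outside $B_{t_n}$, and its jump set lies in $J_{V'}\cup J_{z_n}\cup J_{\tilde W_n}$. By \eqref{eq:screen} and Lemma \ref{lem:cutoff}, both $\nabla u_n'-\nabla v'$ and $\delta_n^{-1}\curl u_n'-L\nabla u_n'$ have norm $o(1)$ in $L^2(B_{t_n})$. Minimality therefore gives
$$E_{Q_n}(U_n,B_a)\le E_{Q_n}(U_n',\overline{B_{t_n}})\le E_0(V',B_b)+o(1).$$
Letting $b\to a$ and using Lemma \ref{lem:compact}, we find
$$E_0(V,B_a)\le\liminf_nE_{Q_n}(U_n,B_a)\le\limsup_nE_{Q_n}(U_n,B_a)\le E_0(V',B_a).$$
Thus $V\in\MM_0(B_1)$.

For $V'=V$ we get $E_{Q_{\delta_n}}(U_n,B_a)\to E_0(V,B_a)$. This energy is the sum of the $Q_0$ term, the area, and the nonnegative term $\|\delta_n^{-1}\curl u_n-L\nabla u_n\|^2_{L^2(B_a)}$. The first two are lower semicontinuous on open sets, so they converge, and the third tends to zero. The remaining assertions follow.
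\end{proof}

\subsection{Two properties of the limit problem}
Cracks of the limit problem could contain arbitrarily thin wires, so we do not expect smallness of the energy alone to rule them out. It does so if most spheres miss the crack.

\begin{lemma}\label{lem:spheres}
There is $\eps_0>0$ with the following property. Let $V=(v,\psi)\in\MM_0(B_1)$ with $E_0(V,B_1)\le\eps_0$. Suppose that, for all $t$ in a set $T\subset(0,1/2)$ with $|T|\ge1/2-10\eps_0$, the label $\psi$ is constant on $S_t$ and $v|_{S_t}\in H^1(S_t)$. Then, in $B_{1/8}$, $\psi$ is constant and $v$ is an equilibrium.
\end{lemma}

\begin{proof}
After removing a null set from $T$, the traces of $V$ on $S_t$, $t\in T$, are its restrictions, and the tangential derivatives of $v|_{S_t}$ are given by $\nabla v$. Let $t\in T$, $t>1/8$. Since $\curl v=0$, the tangential parts of $v^1$ and $v^2$ are gradients of functions in $H^2(S_t)$. Solve the Dirichlet problems for $\Delta^2$ and $\tilde\Delta^2$ with data in $H^2(S_t)\times H^1(S_t)$. The solutions lie in $H^{5/2}(B_t)\subset W^{2,3}(B_t)$, see \cite{LM}. Hence there is a unique equilibrium $H$ with $H=v$ on $S_t$. It depends linearly on the data, and
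\begin{equation}\label{eq:L3}
\|\nabla H\|_{L^3(B_t)}\le C\|\nabla v\|_{L^2(S_t)} .
\end{equation}
Let $w:=v-H$ in $B_t$ and $w:=0$ outside. Comparing $V$ with $H$, endowed with the label of $S_t$, gives
\begin{equation}\label{eq:excess}
e:=\int_{B_t}Q_0(\nabla w)\,dx+\mu_V(B_t)\le-2\int_{B_t}Q_0(\nabla H,\nabla w)\,dx .
\end{equation}

If $\eps_0$ is small, the maximal inequality gives $t_*\in(1/8,1/4)$ with $|(t_*,t_*+s)\sm T|\le s/10$ for all $s\le1/4$. Let $d_k:=4^{-k-1}$ and $T_k:=T\cap(t_*+d_k/2,t_*+d_k)$, so that $|T_k|\ge2d_k/5$. We choose radii $t_k\in T_k$ inductively, and we write $H_k,w_k,e_k$ for the corresponding objects.

Choose $t_0$ with $\|\nabla v\|^2_{L^2(S_{t_0})}\le C\eps_0$. Then $e_0\le C\eps_0$ by \eqref{eq:L3}. Given $t_k$ with $e_k\le1$, choose $t_{k+1}$ with $\|\nabla w_k\|^2_{L^2(S_{t_{k+1}})}\le Ce_k/d_k$. We have $\|\nabla H_k\|_{L^2}\le C$. Interior estimates, and \eqref{eq:L3} for the data $w_k$, yield
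$$\|\nabla H_k\|_{L^\infty(B_{t_{k+1}})}\le Cd_k^{-3/2},\qquad\|\nabla(H_{k+1}-H_k)\|_{L^3(B_{t_{k+1}})}\le C(e_k/d_k)^{1/2}.$$
In \eqref{eq:excess} for $t_{k+1}$, apply Lemma \ref{lem:release} to $H_k$ with $q=12$ and to $H_{k+1}-H_k$ with $q=3$. Since $\HH^2(J_{w_{k+1}})\le e_k$, we obtain
$$e_{k+1}\le C\big(d_k^{-3/2}e_k^{5/8}+d_k^{-1/2}e_k^{3/4}\big)e_{k+1}^{1/2},\qquad\text{and so}\qquad e_{k+1}\le C\,64^k e_k^{5/4}.$$
For small $\eps_0$, this keeps $e_k\le1$ and forces $e_k\to0$. Hence $\mu_V(B_{t_*})=0$. In this ball $\psi$ is constant and $v\in H^1$, and $v$ is an equilibrium by minimality.
\end{proof}

The second property is an elimination lemma of the kind familiar from minimal partitions. It fixes the constant $\theta$ for the rest of the paper.

\begin{lemma}\label{lem:elim}
There is $\theta\in(0,10^{-4})$ with the following property. Let $V\in\MM_0(B_1)$ with $\mu_V(B_1)\le2\theta$. Suppose that $B_{3/4}$ is partitioned, up to a null set, into sets $G_i$ of finite perimeter with $\HH^2(B_{3/4}\cap\partial^*G_i\sm J_V)=0$. Suppose also that, on each $G_i$, the label is constant and $v$ is a curl-free polynomial of degree at most $d_0$. Then $\mu_V(B_{7/10})=0$.
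\end{lemma}

\begin{proof}
The relative perimeters of the $G_i$ add up to at most $4\theta$. By the relative isoperimetric inequality, one of the sets, say $G$, satisfies $m(3/4)\le C\theta^{3/2}$, where $m(t):=|B_t\sm G|$. Let $V=(P,j)$ on $G$. Since $P$ has bounded degree and $\int_G|\nabla P|^2\le4\pi$, we have $|\nabla P|\le C$ in $B_1$. Comparison with $(P,j)$ in $B_t$ gives
$$\mu_V(B_t)\le Cm(t)+m'(t)\qquad\text{for a.e. }t<3/4 .$$
By the isoperimetric inequality, $m^{2/3}\le C(\mu_V(B_t)+m')\le C(m+m')$. For small $\theta$ this becomes $m^{2/3}\le Cm'$. If $m(0.72)>0$, integration gives $m(3/4)\ge c>0$, which is impossible for small $\theta$. Hence $m=0$ on $(0,0.72)$, and the claim follows from the displayed inequality.
\end{proof}

\section{Dimension of the singular set: Proof of Theorem \ref{th:main}}\label{sec:dimension}

\subsection{Branching and proof of the statement}
A ball $B(x,r)\subset\subset\Omega$ is \emph{critical} for a field $U$ if
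$$\mu_U(B(x,2r/3))>\theta r^2/4\qquad\text{and}\qquad\mu_U(\overline{B(x,r)})<2\theta r^2 .$$
Such balls are found by a stopping time. Let $B(x,s)\subset\subset\Omega$, and let $x$ be a point of density one of the rectifiable set $J_U$. Then
\begin{equation}\label{eq:stop}
\mu_U(\overline{B(x,s)})\le\theta s^2\quad\Longrightarrow\quad B(x,r)\text{ is critical for some }r\le s .
\end{equation}
Indeed, halve the radius until the inequality on the left fails, and let $r$ be the last radius for which it holds.

For an open set $O$, let $\mathcal R(U,O)$ be the supremum of $\sum r_i$ over all finite families of critical balls $B(x_i,r_i)$ whose closures are disjoint and contained in $O$. The heart of the proof is the following lemma, which we prove in Subsection \ref{sec:branch}.

\begin{lemma}\label{lem:branch}
There are $\eps,c>0$ such that, if $Q\in\QQ_\eps$ and $U\in\MM_Q(B_1)$ satisfies
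\begin{equation}\label{eq:weakcrit}
\mu_U(\overline{B_{2/3}})\ge\theta/4\qquad\text{and}\qquad\mu_U(B_1)\le2\theta,
\end{equation}
then $\int_{B_1}|\nabla u|^2\,dx\ge c$ and $\mathcal R(U,B_{3/4})>4$.
\end{lemma}

\begin{proposition}[Branching]\label{prop:branch}
Let $Q\in\QQ_\eps$, with $\eps$ as in Lemma \ref{lem:branch}. There is $\lambda\in(0,1/2]$ such that, for all $U\in\MM_Q(\Omega)$ and all critical balls $B(x,r)$, the ball $B(x,3r/4)$ contains the disjoint closures of finitely many critical balls with radii $r_i\ge\lambda r$ and $\sum r_i>4r$.
\end{proposition}

\begin{proof}
Otherwise, after rescaling, there are $U_n\in\MM_Q(B_1)$ satisfying \eqref{eq:weakcrit} for which the conclusion fails in $B_1$ with $\lambda=1/n$. By Proposition \ref{prop:limit}(a), a limit $V$ belongs to $\MM_Q(B_1)$ and satisfies \eqref{eq:weakcrit}. Lemma \ref{lem:branch} gives a finite family of critical balls for $V$ in $B_{3/4}$ with $\sum r_i>4$. Since $\mu_{U_n}\to\mu_V$, these balls are critical for $U_n$ when $n$ is large. This is a contradiction.
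\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{Step 1: Existence.}
Apply Lemma \ref{lem:compact} in $B_2$ to a minimizing sequence. The shell $B_2\sm B_1$ carries a single label, and we may take the corresponding constants to be zero. Then $v=g$ in the shell, and $v$ is a minimizer by lower semicontinuity.

\emph{Step 2: There is a critical ball.}
We fix $\kappa$ small and claim that, for $\eps$ small enough, each minimizer has a critical ball in $B_1$. Otherwise there are $Q_n\in\QQ_{1/n}$ and minimizers $u_n$ without one. Note that $g$ is an equilibrium with $\rho(g)=(2\kappa,0)$. Comparing with $g+z_n$, where $z_n$ is as in \eqref{eq:screen} for $f=L\nabla g$, we get
\begin{equation}\label{eq:upper}
\limsup_nE_{Q_n}(u_n,\overline{B_1})\le\int_{B_1}Q_0(\nabla g)\,dx\le C\kappa^2<\theta/16 .
\end{equation}
By \eqref{eq:stop} with $s=1/4$, we have $\HH^2(J_{u_n}\cap B_{1/2})=0$ for large $n$. Thus $u_n\in H^1(B_{1/2})$, and $\curl u_n$ is divergence-free there. Take a limit, normalized as in Step 1. By \eqref{eq:noField}, $\dv L\nabla v=0$ in $B_{1/2}$.

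On the other hand, let $w:=v-g$ and $e:=\int Q_0(\nabla w)\,dx+\HH^2(J_w)$. Lower semicontinuity, \eqref{eq:upper}, and Lemma \ref{lem:release} with $q=6$ give
$$e\le-2\int_{B_1}Q_0(\nabla g,\nabla w)\,dx\le C\kappa\,\HH^2(J_w)^{1/2}\|\nabla w\|_{L^2}\le C\kappa e .$$
For small $\kappa$ this means $\nabla v=\nabla g$, which contradicts $\rho(g)\neq0$.

\emph{Step 3: The set $\Sigma$.}
Let $u$ be a minimizer. Starting from a critical ball of radius $r_0$, apply Proposition \ref{prop:branch} repeatedly. This produces a tree of nested closed critical balls. Define $\eta\in(0,1]$ by $\lambda^\eta=1/2$. The children of a ball of radius $r$ satisfy
\begin{equation}\label{eq:tree}
\lambda r\le r_i\le3r/4,\qquad\sum\nolimits_ir_i^{1+\eta}\ge2r^{1+\eta}.
\end{equation}
Let $\Sigma$ be the set of points that lie in a ball of every generation. It is compact, and it is contained in $K$ because each critical ball meets $K$. If $x\in\Sigma$ lies in a tree ball of radius $r$, then it lies in one of its children, so the tree ball contains $B(x,r/4)$. The lower limit in (i) is therefore at most $32\theta<1/100$.

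Distribute a unit mass down the tree, dividing the mass of each ball among its children in proportion to $r_i^{1+\eta}$. This defines a probability measure $m$ on $\Sigma$. By \eqref{eq:tree}, a tree ball of radius $r$ has mass at most $(r/r_0)^{1+\eta}$. Given $s<r_0$, consider the tree balls of radius at most $s$ whose parent has radius larger than $s$. They are disjoint, they cover $\Sigma$, and their radii are at least $\lambda s$. So at most $(3/\lambda)^3$ of them meet a given ball of radius $s$. Thus $m(B(x,s))\le Cs^{1+\eta}$, and $\dim\Sigma\ge1+\eta$.

\emph{Step 4: Integrability.}
By Lemma \ref{lem:branch}, a critical ball of radius $r$ satisfies $\int|\nabla u|^2\ge cr^2$. For $p=4-2\eta$, H\"older's inequality gives $\int|\nabla u|^p\ge c'r^{3-p/2}=c'r^{1+\eta}$ on this ball. By \eqref{eq:tree}, the disjoint balls of generation $k$ contribute at least $c'2^kr_0^{1+\eta}$ in total. Letting $k\to\infty$ proves (ii).
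\end{proof}

\subsection{Proof of the branching lemma}\label{sec:branch}

\begin{proof}[Proof of Lemma \ref{lem:branch}]
Suppose that the lemma is false. Then there are $Q_n\in\QQ_{1/n}$ and $U_n\in\MM_{Q_n}(B_1)$ satisfying \eqref{eq:weakcrit} such that, along a subsequence, either $\|\nabla u_n\|_{L^2}\to0$ or $\mathcal R(U_n,B_{3/4})\le4$. By Proposition \ref{prop:limit}, a limit $V=(v,\psi)$ lies in $\MM_0(B_1)$ and satisfies \eqref{eq:weakcrit}. We will construct a partition as in Lemma \ref{lem:elim}. That lemma then contradicts $\mu_V(\overline{B_{2/3}})\ge\theta/4$.

If $\|\nabla u_n\|_{L^2}\to0$, then $\nabla v=0$, and $V$ is piecewise constant on a Caccioppoli partition with interfaces in $J_V$, see \cite[Theorem 4.23]{AFP}. So we assume $\mathcal R(U_n,B_{3/4})\le4$ from now on.

\emph{Step 1: Good balls.}
For open $O\subset B_{3/4}$, set $\nu(O):=\liminf_n\mathcal R(U_n,O)$. For disjoint open sets $O_i$ we have $\sum_i\nu(O_i)\le4$. Let $\eps_1:=\min\{\eps_0,\theta/16\}$, with $\eps_0$ from Lemma \ref{lem:spheres}. Call $B(x,r)\subset B_{3/4}$ \emph{good} if
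$$E_0(V,B(x,r))<\eps_1r^2\qquad\text{and}\qquad\nu(B(x,r))<\eps_1r .$$
For $\HH^2$-a.e.\ $x\notin J_V$ we have $r^{-2}E_0(V,B(x,r))\to0$, by the standard density estimates for measures \cite[Section 2.9]{AFP}. By Vitali's covering lemma, the points where the second inequality fails for arbitrarily small $r$ form a set of $\HH^1$ measure at most $40/\eps_1$. Hence $\HH^2$-a.e.\ point of $B_{3/4}\sm J_V$ is the center of a good ball.

\emph{Step 2: In a good ball, most spheres miss the crack.}
Fix a good ball and rescale it to $B_1$. Pass to a subsequence along which $\mathcal R(U_n,B_1)<\eps_1$, $\mu_{U_n}(\overline{B_{3/4}})<\eps_1$, and
\begin{equation}\label{eq:fast}
\sum_n\int_{B_{1/2}}\big(|\nabla u_n-\nabla v|^2+|\delta_n^{-1}\curl u_n-L\nabla v|^2\big)\,dx<\infty .
\end{equation}
By \eqref{eq:stop} with $s=1/4$, $\HH^2$-a.e.\ point of $J_{U_n}\cap B_{1/2}$ is the center of a critical ball compactly contained in $B_1$. By Vitali's lemma, $J_{U_n}\cap B_{1/2}$ is covered, up to an $\HH^2$-null set, by balls whose diameters add up to at most $10\eps_1$.

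Fix $x_0\in B_{1/2}$. By slicing, $U_n$ restricts to an $H^1$ function on $\partial B(x_0,t)$ for all $t<1/2-|x_0|$ outside a set of measure at most $10\eps_1$. Let $T(x_0)$ be the set of $t$ for which this happens for infinitely many $n$. By Fatou's lemma, its complement in $(0,1/2-|x_0|)$ also has measure at most $10\eps_1$. We remove a null set from $T(x_0)$, so that the integrand of \eqref{eq:fast} tends to zero in $L^1(\partial B(x_0,t))$ and $U_n-c_n^\psi\to(v,0)$ a.e.\ on this sphere.

\emph{Step 3: The limit is a polynomial near the center.}
Let $t\in T(0)$. Along a subsequence, $U_n$ minus its mean on $S_t$ converges in $H^1(S_t)$. Since $|c_n^i-c_n^j|\to\infty$ for distinct labels, $\psi$ is constant on $S_t$, and $v|_{S_t}\in H^1(S_t)$. By Lemma \ref{lem:spheres}, $\psi$ is constant and $v$ is an equilibrium in $B_{1/8}$.

Now let $x_0\in B_{1/16}$ and $t\in T(x_0)\cap(0,1/16)$. For infinitely many $n$, Stokes' theorem shows that $\curl u_n^1$ and $\curl u_n^2$ have zero flux through $\partial B(x_0,t)$. We divide by $\delta_n$ and pass to the limit. Both blocks of $L\nabla v$ then have zero flux, that is,
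$$\int_{B(x_0,t)}\rho(v)\,dx=0 .$$
The left-hand side is analytic in $t$, and it vanishes on a set of positive measure because $10\eps_1<1/16$. So it vanishes for all $t<1/16$, and $\rho(v)(x_0)=0$. By Lemma \ref{lem:poly}, $v$ is a polynomial of degree at most $d_0$ in $B_{1/16}$.

\emph{Step 4: The partition.}
Return to the original scale. Let $O$ be the open set of points of $B_{3/4}$ near which $\psi$ is constant and $v$ is a curl-free polynomial of degree at most $d_0$. By Steps 1 and 3, $B_{3/4}\sm O$ is contained in $J_V$ up to an $\HH^2$-null set. Hence the connected components of $O$ have finite perimeter, and their boundaries in $B_{3/4}$ lie in $J_V$ up to such a set. On each component, $V$ is given by one polynomial and one label. This is the required partition.
\end{proof}

\section{Crack fronts for the Griffith energy: Proof of Theorem \ref{th:fronts}}\label{sec:fronts}

Part (ii) follows from (i). By \cite[Lemma 3.3, Theorem 2.7]{LL}, every blow-up of $K$ is the crack of a pair that is minimal in $\R^3$ among competitors preserving the separation of points. The complement of a half-plane is connected, so in that case the constraint is void.

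Suppose that (i) is false. Then there are $\mathbb C_n\in\mathcal C_{1/n}$, with parameters $\delta_n\to0$, and local minimizers $(u_n,K_n)$ in $\R^3$ whose cracks are half-planes. We place the origin on their edges. Write $\mathbb C_ne:e=|\BB^ne|^2$, where $\BB^n=R_n\BB_{\delta_n}$ and the $6\times6$ matrices $R_n$ converge to the identity. The fields $s_n:=\BB^ne(u_n)$ satisfy
\begin{equation}\label{eq:growth}
\int_{B_R}|s_n|^2\,dx\le4\pi R^2\qquad\text{for all }R>0 .
\end{equation}
Along a subsequence, $s_n\rightharpoonup s=(s',s'',s_5,s_6)$ in $L^2_{\rm loc}$, where $s',s''\in\R^2$. We show that $s=0$, and then that the edge of $K_n$ can be retracted with a gain of energy.

\emph{Step 1: Wires and discs relax five components.}
Let $z$ have compact support and be smooth with bounded gradient outside a compact set $\Gamma$. Compare $(u_n,K_n)$ with $(u_n+az,K_n\cup\Gamma)$, optimize over $a\in\R$, and let $n\to\infty$. This gives
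$$\Big(\int s\cdot\BB_0e(z)\,dx\Big)^2\le\HH^2(\Gamma)\int|\BB_0e(z)|^2\,dx .$$
For $y$ as in Lemma \ref{lem:wires}, the maps $(y_1,-y_2,0)$ and $(y_2,y_1,0)$ have $\BB_0e$ converging to $ge_1$ and $ge_2$, respectively. Adding such maps to $z$, we can replace the first two components of $\BB_0e(z)$ by any compactly supported $f\in L^2(\R^3;\R^2)$, at no cost in area. With $\omega:=\partial_3z'+\nabla'z_3$, we obtain
\begin{equation}\label{eq:relax}
\Big(\int\big(s'\cdot f+s''\cdot\omega+s_5\,\partial_3z_3\big)\,dx\Big)^2\le\HH^2(\Gamma)\int\big(|f|^2+|\omega|^2+|\partial_3z_3|^2\big)\,dx .
\end{equation}
The choice $\Gamma=\emptyset$ gives $s'=0$, $\partial_3s''=0$, and $\dv's''+\partial_3s_5=0$.

Now take $f=0$. Let $\zeta$ be odd, compactly supported, and smooth up to $0$ from each side, with $\zeta(0^+)=1$, and set $\zeta_T(x_3):=\zeta(x_3/T)$. For $\phi\in C_c^\infty(\R^2;\R^2)$, use $z=(\phi(x')\zeta_T,0)$, with $\Gamma$ a fixed horizontal disc. Then \eqref{eq:relax} reads $4(\int s''\cdot\phi\,dx')^2\le C/T$. So $s''=0$, and hence $\partial_3s_5=0$. For scalar $\phi$, use $z=(-\nabla'\phi\int_{-\infty}^{x_3}\zeta_T,\ \phi\,\zeta_T)$, for which $\omega=0$. In the same way, $s_5=0$.

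\emph{Step 2: Reduction to the plane.}
Fix $n$ and drop the index. Choose an orthonormal frame $(\tau,\nu,t)$, with coordinates $(y_1,y_2,y_3)$, such that $K=\{y_2=0,\ y_1\le0\}$. The map $u$ solves the equations of elasticity with zero traction on $K$, and Korn's inequality holds on $B_R\sm K$ with a constant independent of $R$. By difference quotients in the direction $t$, Caccioppoli's inequality, and \eqref{eq:growth},
$$\int_{B_R}|e(\partial_tu)|^2\,dx\le C,\qquad\int_{B_R}|e(\partial_t^2u)|^2\,dx\le CR^{-2}.$$
Thus $e(\partial_tu)$ is independent of $y_3$ and square integrable, so it vanishes, and $\partial_tu$ is a rigid motion. By \eqref{eq:growth} and Korn's inequality, it is a constant orthogonal to $t$. After subtracting an infinitesimal rotation, $u$ depends only on $y=(y_1,y_2)$. Korn's inequality on dyadic slit discs shows that, after subtracting another one, $\int_{|y|<R}|\nabla u|^2\,dy\le CR$ for all $R$.

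In particular, $t\cdot e(u)t=0$. In terms of $\tilde s:=\BB_\delta e(u)$, this says that
$$\Big(\frac{t_1^2+t_2^2}{2\delta}+t_3^2\Big)\tilde s_6$$
is a linear combination of $\tilde s_1,\dots,\tilde s_5$ with bounded constant coefficients. The factor in parentheses is at least $1/2$. By Step 1 we conclude that $s_6=0$, so $s_n\rightharpoonup0$.

\emph{Step 3: The crack-tip field.}
This step is classical, see \cite{Stroh}, but we need formulas that are uniform in $n$. Identify $\xi\in\R^2\sm\{0\}$ with $\xi_1\tau+\xi_2\nu$. Let $\Pi(\xi)$ be the orthogonal projection of $\R^6$ onto the complement of $\{\BB^n(a\odot\xi):a\in\R^3\}$.

Let $w(y)$ be a tempered solution of the elasticity equations with jump $\gamma(y_1)$ and continuous traction across $\{y_2=0\}$, and let $s_w:=\BB^ne(w)$. For $\xi\ne0$ we have $\hat s_w=\BB^n(i\hat w\odot\xi)-\BB^n(\hat\gamma\odot\nu)$, and the equations say that $\Pi\hat s_w=\hat s_w$. Hence
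\begin{equation}\label{eq:fourier}
\hat s_w(\xi)=-\Pi(\xi)\,\BB^n\big(\hat\gamma(\xi_1)\odot\nu\big).
\end{equation}
For compactly supported $\gamma\in H^{1/2}$, this formula gives the map $w_\gamma$ of least energy with jump $\gamma$. By Plancherel's theorem, its energy is
\begin{equation}\label{eq:M}
c_0\int|\xi_1|\,\overline{\hat\gamma}\cdot M\hat\gamma\,d\xi_1,\qquad\text{where}\quad b\cdot Mb:=\int_\R\big|\Pi(1,r)\BB^n(b\odot\nu)\big|^2dr
\end{equation}
and $c_0>0$ is universal. The real symmetric matrix $M$ is positive definite, since an identity $b\odot\nu=a\odot(\tau+r\nu)$ forces $b$ to be parallel to $\tau+r\nu$.

Let $g$ be the jump of $u$. It lies in $H^{1/2}_{\rm loc}$, it vanishes for $y_1>0$, and $\int_{-R}^0|g|^2\le CR^2$. For $\gamma\in C_c^\infty((-\infty,0);\R^3)$, we have $w_\gamma=O(|y|^{-1})$ and $\nabla w_\gamma=O(|y|^{-2})$ at infinity. We may thus integrate $\int\mathbb C_ne(u):e(w_\gamma)$ by parts in both ways. One way gives zero, as $u$ is free of traction on $K$. The other gives a nonzero multiple of $\int g\cdot M(-\Delta)^{1/2}\gamma$. Hence $(-\Delta)^{1/2}g=0$ on $(-\infty,0)$.

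The even Poisson extension of $g$ is therefore harmonic outside the half-line $\{y_2=0,\ y_1\ge0\}$ and vanishes on it. It has locally finite energy and grows at most like $|y|^{1/2}$. By separation of variables, $g=b\sqrt{(y_1)_-}$ for some $b\in\R^3$.

\emph{Step 4: The energy release rate tends to zero.}
Restore the index $n$, and set $\sigma_n(r):=\Pi_n(1,r)\BB^n(b_n\odot\nu_n)$. By \eqref{eq:fourier}, there is a universal $c_1\ne0$ with
$$\hat s_n(\xi)=c_1\,\xi_1^{-3/2}\sigma_n(\xi_2/\xi_1)\qquad\text{for }\xi_1>0 .$$
By Step 2 and \eqref{eq:growth}, $s_n\to0$ as tempered distributions in $y$. So $\sigma_n\to0$ in $\mathcal D'(\R)$.

The kernel of $\BB_0$ is spanned by ${\rm diag}(1,1,0)$, which is not of the form $a\odot\xi$. Hence $|\BB^n(a\odot\xi)|\ge c|a||\xi|$ for large $n$, with $c$ independent of $n$. By Cramer's rule, $\sigma_n=P_n/q_n$. Here the Gram determinant $q_n$ is a polynomial uniformly comparable to $(1+r^2)^3$, and $P_n$ is a vector polynomial of degree at most $6$. In fact its degree is at most $5$, because $\Pi_n(0,1)\BB^n(b_n\odot\nu_n)=0$.

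If the coefficients of $P_n$ did not tend to zero, we could normalize them and extract a nonzero limit $P/q$. This would contradict $\sigma_n\to0$ in $\mathcal D'(\R)$. Therefore
\begin{equation}\label{eq:small}
b_n\cdot M_nb_n=\|\sigma_n\|_{L^2(\R)}^2\to0 .
\end{equation}

\emph{Step 5: Retracting the edge.}
Fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[-1,1]$. By \eqref{eq:M}, the least energy of a map with jump $\chi g_n$ is $C_\chi\,b_n\cdot M_nb_n$. By \eqref{eq:small} and density, for some large $n$ there is a compactly supported $w(y)$ with this jump and energy at most $1/2$.

Let $\chi_T(y_3)$ be a cutoff function with bounded derivative, equal to $1$ on $[-T,T]$ and supported in $[-T-1,T+1]$. The map $u_n-\chi_Tw$ does not jump on the rectangle $\{-1<y_1\le0,\ y_2=0,\ |y_3|<T\}$. We may thus remove this rectangle, of area $2T$, from $K_n$. Since $\chi_Tw$ jumps only on $K_n$, the Euler--Lagrange equation shows that the elastic energy increases by the energy of $\chi_Tw$, which is at most $T+O(1)$. For large $T$ this contradicts minimality, and Theorem \ref{th:fronts} is proved. \qed

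\end{document}
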